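\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Fuk}{\mathcal{F}uk}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Homological mirror symmetry for all cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
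We prove homological mirror symmetry for the Milnor fibre of an arbitrary smoothing of an arbitrary cusp surface singularity. Looijenga's construction compactifies such a Milnor fibre to a rational surface $Y$, with an anticanonical cycle $D$ which contracts to the dual cusp. We show that the Milnor fibre is Liouville deformation equivalent to the mirror of $(Y,D)$ built by Hacking and Keating, as they predicted. Its wrapped Fukaya category is therefore the derived category of coherent sheaves on $Y_e\setminus D$, where $Y_e$ is a distinguished deformation of $Y$. The main step is to construct a special Lagrangian torus fibration on the entire Milnor fibre, singular fibres included.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mirror symmetry has been tied to the deformation theory of cusp singularities since Gross, Hacking and Keel used it to prove Looijenga's criterion for a cusp to be smoothable \cite{GHK1}. For the hypersurface cusps $x^p+y^q+z^r+xyz$, Keating \cite{Keating} lifted this relationship to Kontsevich's homological mirror symmetry, starting from an explicit Lefschetz fibration on the Milnor fibre. Most cusps are not hypersurfaces. Their embedding dimensions are unbounded, they can have several topologically distinct smoothings, and in general no usable equations are known for these. In this paper we prove homological mirror symmetry for every smoothing of every cusp.

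Let $(X,x)$ be a cusp singularity: a normal surface germ whose minimal resolution has a cycle of rational curves as its exceptional locus. Let $(\mathcal X,x)\to(\C,0)$ be a smoothing, with fibres $X_t$. Embed $(\mathcal X,x)$ in some $(\C^m,0)$, and let $\rho$ be the squared norm. The \emph{Milnor fibre} is the Stein domain
\begin{equation}
M=X_t\cap\{\rho\le\epsilon\},\qquad 0<|t|\ll\epsilon\ll1,
\end{equation}
with Liouville form $-d^c\rho=-d\rho\circ J$. We call two Liouville domains \emph{deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of Liouville forms. Such domains have equivalent wrapped Fukaya categories. We have $c_1(M)=0$, and $b_1(M)=0$ by \cite{GreuelSteenbrink}, so $M$ has a unique grading.

\subsection{Motivation: candidate mirror spaces following Looijenga and Hacking--Keating}\label{sec:motivation}

\subsubsection*{Looijenga pairs}
A \emph{Looijenga pair} $(Y,D)$ is a smooth projective rational surface together with a singular nodal anticanonical curve. Looijenga \cite[III.2]{Looijenga} attached such a pair to each smoothing of a cusp; the construction is recalled in Section \ref{sec:cusps}. The cycle $D$ is the exceptional locus of the minimal resolution of the dual cusp, and the Milnor fibre is diffeomorphic to the complement of a neighbourhood of $D$. We call $(Y,D)$ the \emph{Looijenga pair of the smoothing}.

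Let $\bv=(v_1,\dots,v_n)$ be a list of primitive vectors in $N=\Z^2$, with repeats allowed. Take a smooth complete fan having each $v_j$ as a ray generator. For each $j$, blow up the toric surface at a smooth point of its boundary, on the component given by $v_j$. This gives a Looijenga pair $(Y_\bv,D_\bv)$. We say that $\bv$ is a \emph{toric model} of $(Y,D)$ if, for some such fan, $(Y_\bv,D_\bv)$ is deformation equivalent to an iterated blow-up of $(Y,D)$ at nodes of the cycle. Every pair has a toric model \cite[Proposition 1.3]{GHK1}. Each deformation class of pairs has a distinguished member $(Y_e,D)$, for which the mixed Hodge structure of $Y_e\setminus D$ is split \cite{GHK2}. It is obtained by making all of the above blow-ups, iteratively, at the points $-1\in\C^\ast$ of the boundary components.

\subsubsection*{Their mirrors}
The list $\bv$ also defines a symplectic manifold. Choose distinct points $c_jv_j\in N_\R$ with $c_j\ge0$. Regard $N_\R$ as an almost toric base diagram \cite{Symington, Evans} with a node at each $c_jv_j$, whose invariant direction is $v_j$ and whose cut is $[c_j,\infty)v_j$. The radial vector field $E$ is well defined away from the nodes. The total space is exact, and has a Liouville vector field which covers $E$ outside arbitrarily small neighbourhoods of the nodal fibres. Let $M_\bv$ be the preimage of a compact star-shaped domain which contains the nodes in its interior and has smooth boundary transverse to $E$. Up to deformation equivalence, this Liouville domain does not depend on the choices; see \cite{HK1} and \cite[Section 1.1]{Varolgunes}.

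\begin{theorem}[{Hacking--Keating \cite[Theorems 1.1, 1.2 and Section 3]{HK1}}]\label{thm:HK}
Let $\bv$ be a toric model of a Looijenga pair $(Y,D)$. The deformation class of $M_\bv$ depends only on that of $(Y,D)$. It contains the total space of a Lefschetz fibration $w$, whose fibre $\Sigma$ is an elliptic curve with one puncture for each component of $D$, such that
\[
D^b\Fuk^{\to}(w)\cong D^b\Coh(Y_e),\quad D^\pi\Fuk(\Sigma)\cong\Perf(D),\quad D^b\mathcal W(M_\bv)\cong D^b\Coh(Y_e\setminus D).
\]
\end{theorem}

Here $\Fuk^\to$, $\Fuk$ and $\mathcal W$ are the directed, compact and wrapped Fukaya categories over $\C$. The second equivalence is due to Lekili and Polishchuk. We call $M_\bv$ the \emph{Hacking--Keating mirror} of $(Y,D)$.

The domain $M_\bv$ is built by hand from combinatorial data, with no reference to a singularity. Hacking and Keating predicted that, when $D$ is negative definite, it is the Milnor fibre of a smoothing of the dual cusp, that the Looijenga pair of this smoothing is $(Y,D)$ again, and that all Milnor fibres of cusps arise in this way. See the abstract and Section 1.2 of \cite{HK1}, and \cite[Section 1.5]{HK2}.

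\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $M$ be the Milnor fibre of any smoothing of any cusp singularity, and let $(Y,D)$ be the Looijenga pair of the smoothing. Then $M$ is deformation equivalent to the Hacking--Keating mirror of $(Y,D)$. Consequently, after deformation, $M$ carries a Lefschetz fibration $w$, with fibre a punctured elliptic curve $\Sigma$, and there are equivalences
\begin{align}
D^b\Fuk^{\to}(w)&\cong D^b\Coh(Y_e),\label{eq:iso1}\\
D^\pi\Fuk(\Sigma)&\cong\Perf(D),\label{eq:iso2}\\
D^b\mathcal W(M)&\cong D^b\Coh(Y_e\setminus D).\label{eq:iso3}
\end{align}
\end{theorem}

Engel and Friedman \cite{EF} showed that every deformation class of pairs whose cycle is that of the dual cusp comes from some smoothing. Together with this, Theorem \ref{thm:main} confirms all three predictions. What is new here is the identification of the Liouville domain $M$; the equivalences then follow from Theorem \ref{thm:HK}.

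The identification rests on a version of the Strominger--Yau--Zaslow conjecture for $M$.

\begin{theorem}\label{thm:SYZ}
Fix a smoothing of a cusp. For small $t\neq0$, the Milnor fibre is represented by a Stein domain $M\subset X_t$, with K\"ahler form $\omega$ and holomorphic volume form $\Omega$, which admits a continuous map onto a closed disc with the following properties.
\begin{itemize}
\item Away from finitely many interior points of the disc, it is a smooth fibre bundle, whose fibres are tori on which $\omega$ and $\im\Omega$ vanish.
\item Each remaining fibre is a singular special Lagrangian surface, with the topological type of a singular fibre in Kodaira's list.
\end{itemize}
\end{theorem}

The K\"ahler metric is not claimed to be Ricci-flat. We also get a symplectic classification of the Milnor fibres.

\begin{corollary}\label{cor:classification}
For two smoothings of cusp singularities, the following are equivalent:
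\begin{enumerate}
\item their Looijenga pairs are deformation equivalent, for some labelling of the cycles;
\item their Milnor fibres are deformation equivalent as Liouville domains;
\item their Milnor fibres are diffeomorphic as oriented manifolds with boundary.
\end{enumerate}
\end{corollary}

\subsubsection*{Relation to earlier work}
For hypersurface cusps, Theorem \ref{thm:main} is contained in \cite{Keating, HK1}. In that case Kasuya, Kodama, Mitsumatsu and Mori \cite{KKMM} found Lagrangian torus fibrations by deforming the defining equation. Hacking and Keating treated the Milnor fibres of simple elliptic singularities \cite[Section 6.3]{HK1}, and Varolg\"une\c{s} \cite{Varolgunes} recently showed that the Liouville domain of every affine log Calabi--Yau surface is of the form $M_\bv$. These last two results use a projective compactification whose boundary is anticanonical and supports an ample divisor. For a cusp the cycle $D$ is negative definite, and the symplectic form of $M$ does not extend to a K\"ahler form on $Y$ \cite[Section 1.2]{HK1}. Our argument needs neither equations nor a symplectic compactification.

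\subsection{Outline of proof}

Near its boundary, the Milnor fibre is close to a quotient of a tube domain, and so is fibred by special Lagrangian tori (Section \ref{sec:Milnor}). These tori are holomorphic for an auxiliary almost complex structure $K$, tamed by $\re\Omega$. In Section \ref{sec:fibration} we propagate them inwards by a continuity argument. Collins, Jacob and Lin \cite{CJL} used an argument of this kind for complete Ricci-flat surfaces, where $K$ is integrable by hyperk\"ahler rotation. Our $K$ need not be integrable, and we control the singular fibres topologically: a punctured neighbourhood of such a fibre is aspherical, so it contains no holomorphic spheres.

In Section \ref{sec:almosttoric} we turn this fibration into an almost toric one. A generic perturbation makes all singular fibres nodal. A second modification makes $K$ integrable near them, and an Euler characteristic count shows that no new singular fibres appear. The periods of the Liouville form then give a flow on the base which rescales area. This forces all of the invariant lines to be concurrent, so that $M$ is some $M_\bv$ (Theorem \ref{thm:recognition}). Sections \ref{sec:fibration} and \ref{sec:almosttoric} do not involve singularity theory.

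Finally, in Section \ref{sec:comparison} we show that $\bv$ is a toric model of the Looijenga pair of the smoothing. This uses a theorem of Friedman which recognises the deformation class of a pair from its smooth topology.

\section{Torus fibrations on domains with fibred boundary}\label{sec:fibration}

\subsection{Background: positive triples and their curves}

Let $M^+$ be a connected oriented four-manifold. A \emph{positive triple} on $M^+$ is a triple of closed two-forms $(\omega,\sigma,\tau)$ such that every non-zero real linear combination of them has everywhere positive square. These are the hypersymplectic structures of \cite{Donaldson}. Our main example is $(\omega,\im\Omega,\re\Omega)$, for any K\"ahler form $\omega$ and holomorphic volume form $\Omega$ on a complex surface.

At each point, the span of $\omega$ and $\sigma$ is the space of real parts of $(2,0)$-forms for a complex structure $K$, which is unique up to sign. The component of $\tau$ orthogonal to this span is a $(1,1)$-form with positive square, so it is definite. We fix the sign of $K$ by requiring that $\tau$ tame it. Let $\Theta$ be the $(2,0)$-form with real part $\omega$. Then
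\begin{equation}\label{eq:b}
\omega=\re\Theta,\qquad \sigma=\re(b\,\Theta),
\end{equation}
where $b$ is a function with values in one component of $\C\setminus\R$. As $\Theta$ vanishes nowhere, $c_1(K)=0$. A real two-plane is $K$-complex if and only if $\omega$ and $\sigma$ both vanish on it.

By a \emph{curve} we mean the image of a simple $K$-holomorphic map from a closed connected Riemann surface. We use the following facts; see \cite{MW} and \cite[Appendix E]{MS}.
\begin{itemize}
\item Near any point, a finite union of curves is carried by a $C^1$ diffeomorphism to a germ of a complex plane curve.
\item Distinct curves meet in finitely many points. Each contributes positively to the intersection number, and contributes one only at a transverse intersection of smooth branches.
\item If a curve $C$ has normalisation of genus $g(C)$, and its singularities have total delta invariant $\delta(C)$, then
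\begin{equation}\label{eq:adjunction}
C\cdot C=2g(C)-2+2\delta(C).
\end{equation}
\end{itemize}

\begin{definition}
A compact connected domain $M\subset M^+$ has \emph{fibred boundary} if $\partial M$ has a closed neighbourhood $A\subset M^+$ which is a smooth fibre bundle over $S^1\times[-1,1]$, whose fibres are $K$-holomorphic tori, and such that $A\cap M$ is the preimage of $S^1\times[-1,0]$.
\end{definition}

Fix such an $M$, and let $\gamma\in H_2(M;\Z)$ be the class of these tori. A \emph{fibre} is a connected finite union $F=\bigcup C_i$ of curves in $M$ such that $\sum m_i[C_i]=\gamma$ for some positive integers $m_i$. We call $F$ \emph{smooth} if it is an embedded torus, and \emph{singular} otherwise.

In $M^+$, the class $\gamma$ is represented by a torus outside $M$. Hence $C\cdot\gamma=0$ for every curve $C\subset M$. By positivity of intersections, a curve in $M$ which meets a fibre is one of its components. It follows that any two fibres are disjoint or equal. In particular, singular fibres do not meet $A$.

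\subsection{Deformations of smooth fibres}

We need McLean's theorem \cite{McLean} in the setting of positive triples.

\begin{lemma}\label{lem:McLean}
Let $T\subset M^+$ be an embedded $K$-holomorphic torus. There is an open embedding $e:T\times \R^2\to M^+$, extending the inclusion of $T\times\{0\}$, such that each $e(T\times\{c\})$ is a curve. Moreover, given a smooth family of positive triples $(\omega_t,\sigma_t,\tau_t)$ through the given one, with $\int_T\omega_t=\int_T\sigma_t=0$, we may choose $e$ to extend to a smooth family of embeddings $e_t$ with the same property for small $t$.
\end{lemma}

\begin{proof}
For a small normal vector field $v$, let $\exp_v:T\to M^+$ be its graph. We want the zeros of
\[
v\longmapsto(\exp_v^\ast\omega_t,\ \exp_v^\ast\sigma_t),
\]
a map whose values are pairs of two-forms with integral zero. Put $\alpha=\iota_v\omega|_T$, and define an endomorphism $P$ of $T^\ast T$ by $P\alpha=\iota_v\sigma|_T$. The linearisation at $v=0$, $t=0$ is
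\[
\mathcal D\alpha=(d\alpha,\,d(P\alpha)).
\]
For each real $c$, the torus $T$ is Lagrangian for the symplectic form $\sigma-c\omega$. Thus $P$ has no real eigenvalues, and $\alpha\wedge P\alpha$ is a definite quadratic expression in $\alpha$. Also, $\mathcal D$ is homotopic through elliptic operators to $(d,\pm d{\ast})$, so its index is zero.

If $dh\in\ker\mathcal D$, then $\int_Tdh\wedge P\,dh=0$ by Stokes' theorem, and so $dh=0$. Hence $\ker\mathcal D$ injects into $H^1(T;\R)$. On the other hand, the two integrals show that the cokernel has dimension at least two. So the kernel has dimension exactly two, and $\mathcal D$ maps onto the pairs with integral zero. The implicit function theorem in H\"older spaces, together with elliptic regularity, gives a smooth two-dimensional family of solutions, depending smoothly on $t$.

A non-zero $\alpha\in\ker\mathcal D$ is locally $dh$, where $h$ solves the elliptic equation $d(P\,dh)=0$. By the similarity principle, the zeros of $\alpha$ are isolated and have negative index. As $\chi(T)=0$, there are none. So the evaluation map of the family is a local diffeomorphism along $T$, and is an embedding once the family is shrunk.
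\end{proof}

\subsection{Extending the fibration}

\begin{proposition}\label{prop:fibration}
Let $M$ have fibred boundary.
\begin{enumerate}
\item A singular fibre is a sphere with one node, a sphere with one ordinary cusp, or a union of embedded spheres of square $-2$ in one of Kodaira's configurations.
\item There are finitely many singular fibres. Their complement $M^\circ$ is a smooth fibre bundle over an oriented surface $B^\circ$, whose fibres are the smooth fibres.
\item We have $\chi(M)=\sum\chi(F)$, summed over the singular fibres, and each term is at least one.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An irreducible fibre has square zero, so $g+\delta=1$ by \eqref{eq:adjunction}. It is therefore an embedded torus, or a sphere with one node or one ordinary cusp. Suppose that $F=\bigcup C_i$ is reducible. From $C_i\cdot\sum m_jC_j=0$ and connectedness, we get $C_i\cdot C_i<0$. By \eqref{eq:adjunction}, each $C_i$ is an embedded sphere of square $-2$. The intersection matrix has the positive null vector $(m_i)$, so it is the negative of an affine ADE Cartan matrix. For $\widetilde A_1$, the two spheres meet transversally twice or have a simple tangency. For $\widetilde A_2$, the three spheres form a triangle or meet in an ordinary triple point. In all other cases the only singularities are nodes. These are Kodaira's configurations.

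(2) We first claim that each fibre $F$ has a neighbourhood containing no singular fibre other than $F$. For smooth $F$, this follows from Lemma \ref{lem:McLean}. For singular $F$, take a regular neighbourhood $U_F$, made of small balls about the singular points and a disc bundle over the rest of $F$. The homeomorphism type of $(U_F,F)$ is determined by the configuration of components, the topological types of the singular points, and the self-intersection numbers. So it agrees with that of a neighbourhood of the corresponding fibre of an elliptic surface. Thus $U_F\setminus F$ is homotopy equivalent to a torus bundle over a circle, and $\pi_2(U_F\setminus F)=0$. Any other singular fibre is disjoint from $F$, and contains a sphere of positive $\tau$-area. It cannot lie in $U_F$, which proves the claim.

Next, every sequence of fibres has a subsequence which converges to a fibre in the Hausdorff topology. Indeed, the $\tau$-areas of curves in the compact set $M$ have a positive lower bound. As the total area is $\int_\gamma\tau$, the number of components and their multiplicities are bounded. The components have genus at most one, so Gromov compactness applies to each of them. The limit is connected, lies in $M$, and supports a positive cycle in the class $\gamma$.

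These two statements imply that there are only finitely many singular fibres, and that the union of all fibres is closed. The set $M^\circ$ is connected, as we have removed a closed subset of codimension two. Within $M^\circ$, the union of the smooth fibres is non-empty and closed. It is open by Lemma \ref{lem:McLean} and the assumption on $\partial M$. So it is all of $M^\circ$, and the lemma provides local trivialisations. The fibres are oriented by $K$, which orients $B^\circ$.

(3) The space $M^\circ$ is homotopy equivalent to the compact manifold obtained by removing the interiors of the $U_F$. In particular, $\pi_1(B^\circ)$ is finitely generated. As $B^\circ$ has non-empty boundary, it is homotopy equivalent to a finite graph, and so $\chi(M^\circ)=0$. Each $\partial U_F$ is a closed three-manifold, so $\chi(M)=\sum\chi(U_F)=\sum\chi(F)$. Every configuration in (1) has $\chi\ge1$.
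\end{proof}

\section{A distinguished almost toric fibration}\label{sec:almosttoric}

For a Lagrangian torus fibration, we identify the tangent space to the base at a regular value with $H^1(T;\R)$, where $T$ is the fibre. This section proves the following.

\begin{theorem}\label{thm:recognition}
Let $M$ have fibred boundary for the positive triple $(\omega,\sigma,\tau)$. Suppose that $\omega=d\lambda$, and that $(M,\lambda)$ is a Liouville domain. Then there is a list $\bv$ of $\chi(M)$ primitive vectors, and a deformation equivalence $M\to M_\bv$. The underlying diffeomorphism takes each torus $T$ of the fibration of $\partial M$ to a fibre, and at the corresponding point of the base we have $E=[\lambda|_T]$.
\end{theorem}

All of our modifications will vanish outside the open set $O=M\setminus A$. Thus $M$ will have fibred boundary throughout.

\subsection{Generic triples}

\begin{lemma}\label{lem:generic}
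After adding a small exact form to $\omega$ and a small closed form to $\sigma$, we may assume that every singular fibre is a sphere with one node.
\end{lemma}

\begin{proof}
A class $c\in H_2(M;\Z)$ with $c\cdot c\neq0$ pairs non-trivially with $H^2_c(O;\R)$. There are countably many such classes. So, by adding to $\sigma$ a small closed form with compact support in $O$, we can arrange that $\int_c\sigma\ne0$ for all of them. This rules out reducible fibres, and is unaffected by further exact perturbations. It remains to rule out cuspidal fibres.

Holomorphic spheres are never regular here, because of the constraints on the periods of $\omega$ and $\sigma$. As with the twistor families used to count curves on K3 surfaces \cite{BryanLeung}, we compensate by adding two parameters. Let $\mathcal P$ be a separable Banach space of pairs $\beta=(\beta_1,\beta_2)$ of smooth one-forms vanishing outside $O$, whose $C^\infty$ closure contains all pairs with compact support in $O$. One of Floer's $C_\varepsilon$ spaces will do. For small $\beta\in\mathcal P$ and $a\in\R^2$, let $K_{\beta,a}$ be the almost complex structure of the triple
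\[
(\omega+d\beta_1+a_1\tau,\ \ \sigma+d\beta_2+a_2\tau,\ \ \tau).
\]
Consider the space of $(u,a,\beta)$ such that $u:\P^1\to O$ is a simple $K_{\beta,a}$-holomorphic map. We claim that it is cut out transversally.

To check this at a given point, rename the forms and the almost complex structure there as $\omega$, $\sigma$ and $K$. The linearised equation is $D_u\xi+\frac12\dot K\circ du\circ j$, with the usual operator $D_u$ \cite[Chapter 3]{MS}. Let $\vartheta$ annihilate its image; it is smooth by elliptic regularity. For a vector field $\zeta$ on $\P^1$ we have
\begin{equation}\label{eq:tangential}
D_u(du(\zeta))=du(\bar\partial\zeta).
\end{equation}
As $\bar\partial$ is surjective on $T\P^1$, the section $\vartheta$ pairs trivially, pointwise, with all terms tangent to $u$.

Let $e\neq0$ be tangent to $u$ at an immersed point. Differentiating the identities $\omega(e,Ke)=\sigma(e,Ke)=0$ gives
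\[
\omega(e,\dot Ke)=-\dot\omega(e,Ke),\qquad \sigma(e,\dot Ke)=-\dot\sigma(e,Ke).
\]
The map $(\omega(e,\cdot),\sigma(e,\cdot))$ is an isomorphism from the normal space to $\R^2$. So the normal part of $\dot K\circ du\circ j$ corresponds to $(u^\ast\dot\omega,u^\ast\dot\sigma)$ under a bundle isomorphism. Away from the finitely many critical points of $u$, we can therefore write
\[
\langle\vartheta,\dot K\circ du\circ j\rangle=h_1\,u^\ast\dot\omega+h_2\,u^\ast\dot\sigma,
\]
where $h_1$ and $h_2$ are smooth functions which determine $\vartheta$. Varying $\beta$ near injective points of $u$ shows that $dh_1=dh_2=0$ on a dense set, so the $h_i$ are constant. Varying $a$ gives $h_i\int u^\ast\tau=0$. Hence $\vartheta=0$, which proves the claim.

By the Sard--Smale theorem, there are arbitrarily small $\beta$ such that, at each simple $K_{\beta,0}$-holomorphic sphere $u$, the linearisation in $(\xi,\dot a)$ alone is surjective. The cokernel of $D_u$ then has dimension at most two. Since $c_1=0$, the index of $D_u$ is four, and so $\dim_\R\ker D_u\le6$.

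We finish with a standard count; compare \cite{Wendl}. Suppose that $du(z_0)=0$. The meromorphic vector fields $\zeta$ on $\P^1$ with at most a simple pole at $z_0$, and no other poles, form a real vector space of dimension eight. For each of them, $du(\zeta)$ is bounded, and is killed by $D_u$ away from $z_0$ by \eqref{eq:tangential}. The singularity at $z_0$ is removable, so $\dim_\R\ker D_u\ge8$. This is a contradiction. Thus all simple spheres are immersed, and there are no cuspidal fibres.
\end{proof}

\subsection{Straightening near a nodal fibre}

Let $C$ be a nodal fibre, with node $q$. Let $u:\P^1\to M$ be its normalisation, with $u(0)=u(\infty)=q$.

\begin{lemma}\label{lem:primitive}
Let $\eta$ be a closed two-form near $C$, with $u^\ast\eta=0$ and $\eta_q=0$. Then, near $C$, there is a primitive of $\eta$ which vanishes at every point of $C$.
\end{lemma}

\begin{proof}
We first work locally. Near a smooth point of $C$, use the relative Poincar\'e lemma. Near $q$, choose coordinates $(\xi,\xi')\in\R^2\times\R^2$ in which $C=\{\xi=0\}\cup\{\xi'=0\}$. The homotopy $(s\xi,\xi')$, $0\le s\le1$, produces a primitive $\beta$ which vanishes along $\{\xi=0\}$. Since $u^\ast\eta=0$, along $\{\xi'=0\}$ it has the form
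\[
\beta=\sum_j f_j(\xi)\,d\xi'_j,\qquad f_j(\xi)=\int_0^1\eta_{(s\xi,0)}\big(\xi,\partial_{\xi'_j}\big)\,ds.
\]
As $\eta_q=0$, we have $f_j=O(|\xi|^2)$. So $\beta-d\big(\sum_j f_j\xi_j'\big)$ vanishes along both branches.

Near $C$, two such local primitives differ by $dh$, for a unique germ $h$ such that both $h$ and $dh$ vanish along $C$. These functions form a cocycle in a fine sheaf, so a partition of unity patches the local primitives together.
\end{proof}

Fix an elliptic K3 surface $S$ with a nodal fibre $C_1$.

\begin{lemma}\label{lem:straighten}
There are one-forms $\beta$ and $\beta'$, supported in any given neighbourhood of $C$, with the following properties.
\begin{enumerate}
\item The triple $(\omega+d\beta,\sigma+d\beta',\tau)$ is positive, and $d\beta$ is as $C^0$-small as we wish.
\item For its almost complex structure, there is a biholomorphism from a neighbourhood of $C$ to a neighbourhood of $C_1$ in $S$. This takes $C$ to $C_1$, and $\omega+d\beta$ to the real part of a holomorphic two-form.
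\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1:\P^1\to S$ be the normalisation of $C_1$, with $u_1(0)=u_1(\infty)$. Fix non-zero tangent vectors $e_0$ and $e_\infty$ to $\P^1$ at $0$ and $\infty$. Scale the holomorphic two-form $\Theta_1$ on $S$ so that
\begin{equation}\label{eq:scale}
\Theta_1(du_1(e_0),du_1(e_\infty))=\Theta(du(e_0),du(e_\infty)).
\end{equation}
Choose a complex line bundle in $u^\ast TM$ complementary to the tangent line, which at $0$ and $\infty$ is tangent to the other branch of $C$. The form $\Theta$ identifies it with $T^\ast\P^1$. Do the same for $u_1$. Comparing the two splittings gives a complex linear isomorphism
\[
L:u^\ast TM\to u_1^\ast TS,\qquad L\circ du=du_1,\qquad L^\ast\Theta_1=\Theta.
\]
By \eqref{eq:scale}, $L_0$ and $L_\infty$ are the same map on $T_qM$.

Let $\Phi$ be a local diffeomorphism near $q$ such that $\Phi\circ u=u_1$ near $0$ and $\infty$. Necessarily $d\Phi_q=L_0$. Fix $\delta>0$. By interpolating linearly on small enough annuli about $0$ and $\infty$, we get a bundle isomorphism $L'$, within $\delta$ of $L$, which satisfies $L'\circ du=du_1$ and equals $d\Phi$ near $0$ and $\infty$. By the tubular neighbourhood theorem, the germ of $\Phi$ at $q$ extends to a diffeomorphism between neighbourhoods of $C$ and $C_1$, with $\Phi\circ u=u_1$ and with derivative $L'$ along $C$.

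With $b$ as in \eqref{eq:b}, put
\[
\omega_1=\re(\Phi^\ast\Theta_1),\qquad\sigma_1=\re\big(b(q)\,\Phi^\ast\Theta_1\big).
\]
Lemma \ref{lem:primitive} applies to $\omega_1-\omega$ and to $\sigma_1-\sigma$. Let $\beta_0$ and $\beta_0'$ be the resulting primitives. Let $r$ be a smooth function on the complement of $C$ which is comparable to the distance from $C$ and has bounded gradient. Then $\beta_0$ and $\beta_0'$ are $O(r)$.

We now use a logarithmic cut-off. Fix a smooth function $\varsigma_0:\R\to[0,1]$, equal to one on $(-\infty,-2]$ and to zero on $[-1,\infty)$. For small $\nu>0$, set $\varsigma=\varsigma_0(\nu\log r)$, $\beta=\varsigma\beta_0$ and $\beta'=\varsigma\beta'_0$. The support of $\varsigma$ shrinks to $C$ as $\nu\to0$, and $|d\varsigma|=O(\nu/r)$. So, once $\nu$ is small enough,
\[
\omega+d\beta=\omega+O(\delta),\qquad
\sigma+d\beta'=\re\Big(\big((1-\varsigma)b+\varsigma\, b(q)\big)\Theta\Big)+O(\delta),
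\]
with constants independent of $\delta$. The coefficient $(1-\varsigma)b+\varsigma\, b(q)$ stays in a fixed compact subset of one component of $\C\setminus\R$. Without the error terms, these two forms therefore span the same plane as $\omega$ and $\sigma$ at each point, and are uniformly independent. This gives (1) for small $\delta$. Where $\varsigma=1$, the new forms are $\omega_1$ and $\sigma_1$, so $\Phi$ is holomorphic. This gives (2).
\end{proof}

\begin{proposition}\label{prop:almosttoric}
In the setting of Theorem \ref{thm:recognition}, after a homotopy of Liouville forms which is constant near $\partial M$, the fibration of $A\cap M$ extends to an almost toric fibration $\pi:M\to B$. The base $B$ is a compact connected oriented surface with one boundary circle. The only singular fibres are $\chi(M)$ nodal ones, each with a single node.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:generic}. By Proposition \ref{prop:fibration}(3), there are now exactly $\chi(M)$ singular fibres, all nodal. Apply Lemma \ref{lem:straighten} near each of them. They remain fibres for the new triple, and they already account for the whole of $\chi(M)$. So Proposition \ref{prop:fibration}(3), applied to the new triple, shows that it has no other singular fibres.

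Near a nodal fibre $C$, the fibres of the elliptic fibration of $S$ are curves homologous to $C$, so they are fibres in our sense. Thus the bundle $M^\circ\to B^\circ$ extends to a smooth map $\pi:M\to B$ with Lagrangian fibres. Near each node, $\pi$ is a holomorphic Morse function, and the symplectic form is the real part of a holomorphic one. Such a singularity is of focus--focus type.

We changed $\lambda$ by a one-form which vanishes near $\partial M$ and has $C^0$-small exterior derivative. So the linear homotopy consists of Liouville forms.
\end{proof}

\subsection{The integral affine base}

We now prove Theorem \ref{thm:recognition}. Take $\pi:M\to B$ as in Proposition \ref{prop:almosttoric}, and continue to write $\lambda$ for the Liouville form.

\subsubsection*{A flow on the base}
Near a regular value, integrate $\lambda$ over a basis of the first homology of the fibres. This gives action coordinates $p=(p_1,p_2)$, well defined up to $GL_2(\Z)$. Hence the vector field
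\[
E=p_1\partial_{p_1}+p_2\partial_{p_2}
\]
is globally defined on $B^\circ$. Its value under a fibre $T$ is $[\lambda|_T]$. In action--angle coordinates we have $\lambda=\sum p_i\,d\theta_i+dH$ for some function $H$, so the Liouville vector field $Z$ satisfies $Z(p_i)=p_i+\partial H/\partial\theta_i$. Thus $E$ is the fibrewise average of $\pi_\ast Z$. In particular, $E$ points strictly outwards along $\partial B$.

Near a node of $B$, take the second basis element to be the vanishing cycle. Then $p_2$ is single-valued and vanishes at the node, and $\{p_2=0\}$ is the invariant line. The function $p_1$ is well defined up to adding integer multiples of $p_2$. Choose a branch of it on the complement of one half of the invariant line. By the standard description of action coordinates at a focus--focus point (\cite{VuNgoc}, \cite[Chapter 6]{Evans}), $p$ extends to a homeomorphism from a neighbourhood of the node onto an open subset of $\R^2$.

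We have covered $B$ by charts whose transition maps are either linear, or linear on each side of a line through the origin. So the local flows $p\mapsto e^sp$ glue to a continuous local flow $\varphi_s$ on $B$. It multiplies affine area by $e^{2s}$. For all $s<0$, it is defined on the whole of $B$, which it maps injectively into the interior.

\subsubsection*{The flow has a global source}
For small $s<0$, the fixed points of $\varphi_s$ are the points where $p=0$. They are isolated, and each has index one. By the Lefschetz fixed point formula, their number is $\chi(B)$. This is odd and at most one, as $B$ is oriented with a single boundary circle. Hence $B$ is a disc, and there is a unique fixed point $o$.

We claim that every backward orbit converges to $o$. If one does not, then its limit set avoids $o$, because $o$ attracts a neighbourhood of itself. The Poincar\'e--Bendixson theorem now gives a periodic orbit. (Its proof only needs flow boxes at non-stationary points, and our charts supply these.) This orbit bounds a disc of finite positive area, which $\varphi_s$ maps onto itself. That contradicts the scaling of area.

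\subsubsection*{The base diagram}
Let $p$ be a chart about $o$, and define
\[
\Psi:B\to\R^2,\qquad \Psi(y)=e^{-s}p(\varphi_s(y))\quad\text{for } s\ll0.
\]
This map is continuous and injective, and conjugates $\varphi_s$ to scalar multiplication. So it is a homeomorphism onto a compact star-shaped set. Let $\Gamma\subset B$ be the union of the forward orbits of the nodes. If $o$ is a node, include in $\Gamma$ the orbit which continues the cut of the chart $p$. The backward orbit of a point of $B\setminus\Gamma$ avoids $\Gamma$, and along it $\Psi$ is the analytic continuation of $p$. Therefore $\Psi$ is a system of action coordinates on $B\setminus\Gamma$.

At a node other than $o$, the orbit of the flow is the invariant line. On either side of this line, $\Psi$ differs from the chart at the node by an element of $GL_2(\Z)$. So $\Psi$ takes the nodes to points $c_jv_j$, with $c_j\ge0$ and $v_j$ primitive. It takes $\Gamma$ into the union of the rays $[c_j,\infty)v_j$, and the invariant direction of the $j$th node is $v_j$. In other words, $\Psi$ presents $B$ by exactly the kind of base diagram used to define $M_\bv$. This is an exact eigenray diagram in the terminology of \cite{GromanVarolgunes}.

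By Symington's theorem (\cite[Corollary 5.4]{Symington}; see also \cite[Theorem 8.5]{Evans} and its proof), two almost toric fibrations over the same nodal integral affine disc are related by a symplectomorphism, which covers the identity outside small neighbourhoods of the nodes. We apply it over a slightly larger open disc, using $A$, and obtain a symplectomorphism $M\to M_\bv$ which is fibred near the boundary. The two Liouville forms are primitives of the same symplectic form, with outward pointing vector fields, so linear interpolation joins them. This completes the proof of Theorem \ref{thm:recognition}. \qed

\section{The boundary of the Milnor fibre}\label{sec:Milnor}

\subsection{Background: cusps and Hirzebruch--Inoue surfaces}\label{sec:cusps}

Every cusp has the following description; see \cite{Hirzebruch}, \cite[III.2]{Looijenga} and \cite[Section 7]{GHK1}. There is a lattice $\Lambda\subset\R^2$ preserved by a matrix $g=\mathrm{diag}(\mu,\mu^{-1})$ with $\mu>1$. The group $G=\Lambda\rtimes g^\Z$ acts freely on $\mathbb H\times\C$, where we use coordinates $z_j=\theta_j+iy_j$. The quotient is compactified to a normal surface $V$ by adding a point $x$ at $y_1y_2=+\infty$, and a point $x'$ at $y_1y_2=-\infty$. The germ $(V,x)$ is the given cusp, and $(V,x')$ is its dual.

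Consider the quadrant
\[
Q=\{y_1>0>y_2\}.
\]
Each $g$-invariant subdivision of $Q$ into cones spanned by bases of $\Lambda$ gives a toroidal resolution of $x'$, whose exceptional locus is a cycle. It is obtained from the minimal resolution by blowing up nodes of the cycle.

Looijenga showed that any smoothing of $(X,x)$ extends to a deformation of $V$ which is trivial near $x'$. Take a nearby fibre, and resolve $x'$ minimally. The result is the Looijenga pair $(Y,D)$ of the smoothing.

On $X\setminus\{x\}$, set
\begin{equation}\label{eq:model}
\phi=\frac1{y_1y_2},\qquad \lambda_0=-d^c\phi=\frac{\phi}{y_1}\,d\theta_1+\frac{\phi}{y_2}\,d\theta_2,\qquad\Omega_0=dz_1\wedge dz_2.
\end{equation}
The function $\phi$ is strictly convex in $y$, hence strictly plurisubharmonic, and tends to zero at $x$. Both $d\lambda_0$ and $\im\Omega_0$ vanish on the tori $\{y=\mathrm{const}\}$, and these tori fibre each level set of $\phi$ over a circle.

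\subsection{Special Lagrangian tori near the boundary}

We first compare $\phi$ with the function $\rho$ used to define the Milnor fibre.

\begin{lemma}\label{lem:nocritical}
There is a punctured neighbourhood of $x$ in $X$ on which none of the functions $(1-s)\rho+s\phi$, $0\le s\le1$, has a critical point.
\end{lemma}

\begin{proof}
In a toric chart of the resolution of $x$, the coordinates $y_j$ are linear combinations of the logarithms of the absolute values of the chart coordinates. So, near each point of the exceptional cycle, $\rho$ and $\phi$ are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. Suppose that the lemma fails. The curve selection lemma for this structure \cite{DriesMiller} gives a definable $C^1$ arc $c:(0,1)\to X\setminus\{x\}$, tending to $x$ at $0$, along which some convex combination of $d\rho$ and $d\phi$ vanishes at each point. The functions $\rho\circ c$ and $\phi\circ c$ are definable and positive, and tend to zero. By the monotonicity theorem, both have strictly positive derivative near $0$. This is a contradiction.
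\end{proof}

\begin{proposition}\label{prop:collar}
For small $t\ne0$, the Milnor fibre is deformation equivalent to a Stein domain $M\subset X_t$, with Liouville form $\lambda=-d^c\psi$, which has fibred boundary for the triple $(d\lambda,\im\Omega,\re\Omega)$. Here $\psi$ is strictly plurisubharmonic, and $\Omega$ is a holomorphic volume form. As $t\to0$, the boundary of $M$, its torus fibration and the form $\lambda$ near it converge smoothly to $\{\phi=\epsilon\}$, the tori $\{y=\mathrm{const}\}$ and $\lambda_0$.
\end{proposition}

\begin{proof}
The cusp is Gorenstein, and $\Omega_0$ generates its dualising sheaf. So $\Omega_0$ extends to a generator of the relative dualising sheaf of $\mathcal X$, which restricts to holomorphic volume forms $\Omega_t$ on the fibres. Work in a small closed ball about $x$ on which this generator is defined and Lemma \ref{lem:nocritical} holds. Choose $\epsilon$ so that $\rho$ and $\phi$ both exceed $2\epsilon$ where $X$ meets the boundary of the ball.

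Let $\psi$ be a regularised maximum of $\phi$ and $a+a'\rho$, where $0<a'\ll a\ll\epsilon$. It is strictly plurisubharmonic on $X$, and equals $a+a'\rho$ near $x$. It equals $\phi$ outside a neighbourhood of $x$ on which both $\rho$ and $\psi$ are less than $\epsilon/2$. Extend $\psi$ smoothly to $\mathcal X$, keeping the formula $a+a'\rho$ near $x$. For small $t$, all of the functions $(1-s)\rho+s\psi$ are strictly plurisubharmonic on $X_t$. By Lemma \ref{lem:nocritical}, they all have $\epsilon$ as a regular value. Their sublevel sets deform the Milnor fibre to $X_t\cap\{\psi\le\epsilon\}$.

Along the compact set $\{\epsilon/2\le\phi\le2\epsilon\}\subset X$, the family $\mathcal X$ is smoothly trivial. Let $\gamma$ be the class of the tori there. Multiply $\Omega_t$ by a constant so that $\int_\gamma\Omega_t=\int_\gamma\Omega_0$, which is real. The triples $(-dd^c\psi,\im\Omega_t,\re\Omega_t)$ then form a smooth family through the model triple, and their first two members have zero period on $\gamma$.

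Apply Lemma \ref{lem:McLean} to finitely many of the model tori, whose deformations cover $\{\phi=\epsilon\}$. Two holomorphic tori in the class $\gamma$ are disjoint or equal, so the local families agree on overlaps. For small $t$, we get a fibration of a neighbourhood of $X_t\cap\{\psi=\epsilon\}$ by special Lagrangian tori, converging smoothly to the model fibration. Let $\bar\psi$ be the average of $\psi$ over these tori. As $\phi$ is constant on the model tori, $\bar\psi-\psi\to0$ smoothly. So the hypersurface $\{\bar\psi=\epsilon\}$ is a union of tori, and is a $C^\infty$-small perturbation of $\{\psi=\epsilon\}$. Let $M$ be the domain which it bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SYZ}]
Apply Proposition \ref{prop:fibration} to this domain. The oriented surface $B^\circ$ has finitely generated fundamental group, one boundary circle, and one end for each singular fibre. Adding a point at each end gives a compact surface $B$, and the bundle extends to a continuous map $M\to B$. This map is surjective on fundamental groups, since $M^\circ\to B^\circ$ and $B^\circ\to B$ are. As $b_1(M)=0$, the surface $B$ is a disc.
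\end{proof}

\section{Comparison of Looijenga pairs}\label{sec:comparison}

By Proposition \ref{prop:collar} and Theorem \ref{thm:recognition}, the Milnor fibre $M$ is deformation equivalent to some $M_\bv$. It remains to relate $\bv$ to the Looijenga pair $(Y,D)$ of the smoothing.

\subsection{Recognising a pair from its complement}

\begin{theorem}[{Friedman \cite[Theorem 5.14]{Friedman}}]\label{thm:Friedman}
Let $(Y,D)$ and $(Y',D')$ be Looijenga pairs whose cycles have the same number of components. Suppose that there is an orientation-preserving diffeomorphism $Y\to Y'$ which takes $[D_i]$ to $[D'_i]$ for each $i$. Then the pairs are deformation equivalent.
\end{theorem}

Consider a pair whose cycle has $k\ge3$ components, and remove an open plumbing neighbourhood of the cycle. The boundary of the resulting \emph{exterior} contains the \emph{meridian link}. This consists of the oriented boundaries of $k$ normal discs, one for each component, framed by nearby normal discs.

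\begin{lemma}\label{lem:link}
Suppose that an orientation-preserving diffeomorphism between the exteriors of two such pairs matches their oriented, framed meridian links up to isotopy. Then the pairs are deformation equivalent, with the components labelled accordingly.
\end{lemma}

\begin{proof}
The plumbing is built from $S^1\times D^3$ by attaching $k$ two-handles, whose cocores are the normal discs. Turned upside down, this says that the closed surface is obtained from the exterior by attaching two-handles along the meridian link, and then gluing in $S^1\times D^3$. The diffeomorphism extends over the two-handles by assumption, and over $S^1\times D^3$ by the theorem of Laudenbach and Po\'enaru \cite{LP}. In the second homology of the plumbing, the classes of the components are determined by their intersection numbers with the normal discs. So the extension matches these classes, and Theorem \ref{thm:Friedman} applies.
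\end{proof}

\subsection{The two meridian links}

Use Proposition \ref{prop:collar} to identify $\partial M$, as a torus bundle, with $\{\phi=\epsilon\}$. The universal cover of its base circle is the branch $\mathcal H$ of the hyperbola $y_1y_2=1/\epsilon$ on which $y_1>0$. Over $\mathcal H$, the first homology of each torus is $\Lambda$. The map $y\mapsto\R_{>0}\cdot(y_1,-y_2)$ is a $g$-equivariant diffeomorphism from $\mathcal H$ to the space of rays in $Q$.

Let $\mathfrak F$ be a $g$-invariant subdivision of $Q$ as in Section \ref{sec:cusps}, with at least three orbits of rays. For each primitive ray generator of $\mathfrak F$, take a linear circle in that class, in the torus over the corresponding point of $\mathcal H$, and frame it by the torus. We do this equivariantly, and call the resulting oriented framed link $\mathcal L(\mathfrak F)\subset\partial M$.

\begin{lemma}\label{lem:Inoue}
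Let $(\widetilde Y,\widetilde D)$ be the iterated blow-up of $(Y,D)$ at nodes given by $\mathfrak F$. Then its exterior is diffeomorphic to $M$, with meridian link $\mathcal L(\mathfrak F)$.
\end{lemma}

\begin{proof}
By Ehresmann's theorem, the complement of the interior of $M$ in $\widetilde Y$ is diffeomorphic to $\{y_1y_2\le1/\epsilon\}\cup\widetilde D$, in the resolution of $V$ at $x'$. The diffeomorphism respects $\widetilde D$ and our identification of the boundary. In the toric charts, we can choose a plumbing neighbourhood of $\widetilde D$ whose boundary is a union of tori $\{y=\mathrm{const}\}$. The meridian of the component given by a ray generator is a circle in that class, in a torus far out along the ray, and is framed by this torus. The region between the plumbing and $\partial M$ is a torus bundle over an annulus. Pushing the meridians across it preserves their order, and gives $\mathcal L(\mathfrak F)$ up to isotopy.
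\end{proof}

\begin{proposition}\label{prop:toricmodel}
The list $\bv$ is a toric model of $(Y,D)$.
\end{proposition}

\begin{proof}
Choose a smooth complete fan in $N_\R$, with primitive ray generators $w_1,\dots,w_k$ in cyclic order, which include all of the $v_j$. Form $(Y_\bv,D_\bv)$ by blowing up distinct points. We identify $M$ with $M_\bv$ by Theorem \ref{thm:recognition}.

We first identify $M$ with the exterior of $D_\bv$, as is also done in \cite{HK2}. For each smooth fibre $T$ of $M$, let $\kappa:H^1(T;\Z)\to H_1(T;\Z)$ be Poincar\'e duality, with an overall sign to be fixed below. Away from the cuts of the base diagram, $H^1(T;\Z)=N$, and $\kappa$ is the orientation-preserving isomorphism $N\to N^\ast$ given by $v\mapsto\pm\det(v,\cdot)$. Thus $M$ is a genus one Lefschetz fibration over a disc, with vanishing cycles $\kappa(v_j)$. Their cuts reach the boundary in the cyclic order of the $v_j$.

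On the other hand, $Y_\bv$ is an almost toric blow-up of the toric surface; see \cite[Section 5.4]{Symington} and \cite[Chapter 9]{Evans}. It fibres over a modified moment polygon in $N^\ast_\R$, and away from the cuts the first homology of a fibre is $N$. Over the $i$th edge, circles of class $w_i$ are collapsed, and these are the meridians. For each $j$ there is a node with vanishing cycle $v_j$, joined by a cut to the edge given by $v_j$. So the exterior of $D_\bv$ is a genus one Lefschetz fibration over a disc with vanishing cycles $v_j$, again in their cyclic order.

In both cases the base is a domain in $H^1(T;\R)$, and the total space has the symplectic orientation. So the orientation conventions agree, and $\kappa$ matches the two ordered collections of vanishing cycles. A Lefschetz fibration over a disc is determined by this data \cite[Chapter 8]{GompfStipsicz}. Hence, for either sign of $\kappa$, there is a fibred, orientation-preserving diffeomorphism from the exterior of $D_\bv$ to $M$ which induces $\kappa$.

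Let $b_i\in\partial B$ be the point on the ray through $w_i$. Up to isotopy, the $i$th meridian goes to a circle of class $\kappa(w_i)$ in the fibre over $b_i$, framed by that fibre. This class is unambiguous even when $b_i$ is on a cut, as it is then invariant under the monodromy. It is the primitive class on the ray of $\kappa(E)$ at $b_i$.

We now express these classes in terms of $\Lambda$. On the boundary, $E=[\lambda|_T]$. For the model form $\lambda_0$ of \eqref{eq:model}, the vector $\kappa([\lambda_0|_T])$ is a non-zero multiple of $(y_1,-y_2)$. Fix the sign of $\kappa$ to make this multiple positive. For small $t$, the ray of $\kappa(E)$ then defines a $g$-equivariant map from $\mathcal H$ to the space of rays in $Q$. On a fundamental domain it is $C^1$-close to the model map, so it too is an order-preserving diffeomorphism.

The lifts to $\mathcal H$ of the points $b_i$ therefore give a $g$-invariant subdivision $\mathfrak F$ of $Q$, whose primitive ray generators are the classes of the meridians. No cut meets $\partial B$ strictly between $b_i$ and $b_{i+1}$, and $(w_i,w_{i+1})$ is a basis of $N$. So each cone of $\mathfrak F$ is spanned by a basis of $\Lambda$. We have shown that the meridian link of $(Y_\bv,D_\bv)$ is isotopic to $\mathcal L(\mathfrak F)$. By Lemmas \ref{lem:link} and \ref{lem:Inoue}, $(Y_\bv,D_\bv)$ is deformation equivalent to $(\widetilde Y,\widetilde D)$.
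\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Milnor fibre is deformation equivalent to $M_\bv$, and $\bv$ is a toric model of $(Y,D)$ by Proposition \ref{prop:toricmodel}. So $M_\bv$ is the Hacking--Keating mirror of $(Y,D)$. Theorem \ref{thm:HK} now gives the Lefschetz fibration and the equivalences \eqref{eq:iso1}, \eqref{eq:iso2} and \eqref{eq:iso3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
Theorems \ref{thm:HK} and \ref{thm:main} show that (1) implies (2), and clearly (2) implies (3).

Suppose that $M\to M'$ is an orientation-preserving diffeomorphism of Milnor fibres. On the boundaries it induces an isomorphism $G\to G'$ of fundamental groups. The subgroup $\Lambda$ is the kernel of the map from $G$ to its torsion-free abelianisation. So we get an isomorphism $a:\Lambda\to\Lambda'$, which conjugates $g$ to $(g')^{\pm1}$. By Waldhausen's theorem \cite{Waldhausen}, after an isotopy the diffeomorphism of the boundaries is fibred, and is affine on the fibres with linear part $a$.

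Since orientations are preserved, the matrix $a\in GL_2(\R)$ is either diagonal with positive determinant, or antidiagonal with negative determinant. In both cases it preserves the sign of $y_1y_2$, so $a(Q)=\pm Q$. The freedom to change the sign of $\kappa$ in the proof of Proposition \ref{prop:toricmodel} gives a fibred, orientation-preserving diffeomorphism of $M'$ which acts by $-1$ on the first homology of the fibres. Composing with it if necessary, we may assume that $a(Q)=Q$. Then $\mathcal L(\mathfrak F)$ is taken to $\mathcal L(a\mathfrak F)$, up to isotopy. By Lemmas \ref{lem:link} and \ref{lem:Inoue}, the corresponding blow-ups of the two Looijenga pairs are deformation equivalent. Contracting $(-1)$-curves in the cycles gives (1).
\end{proof}

\section{Extensions and speculations}

\subsection{Handles and symplectomorphisms}
Theorem \ref{thm:main} transfers to Milnor fibres what is known about the domains $M_\bv$. By \cite{HK1}, the Milnor fibre $M$ of any cusp is deformation equivalent to $D^\ast T^2$ with $\chi(M)$ Weinstein handles attached, along conormal lifts of linear circles. Its completion also carries the Lagrangian translations and nodal slide recombinations of \cite{HK2}, which are mirror to tensor products with line bundles and to automorphisms of $(Y_e,D)$. Hacking and Keating expect these to account for monodromies of the smoothing. We have not proved this. One approach would be to carry out Section \ref{sec:almosttoric} in one-parameter families.

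\subsection{Fillings with vanishing first Chern class}
It is suggested in \cite[Section 1.2]{HK1} that the smoothings of a cusp should correspond to the strong symplectic fillings of its link with $c_1=0$. Without the condition on $c_1$, there are always infinitely many strong fillings \cite{KasuyaOba}. The following example shows that some further hypothesis is needed. It also shows that the positive triple in Theorem \ref{thm:recognition} cannot be replaced by the condition $c_1=0$.

\begin{proposition}
The link of the cusp $x^2+y^3+z^7+xyz$ has a Liouville filling with $c_1=0$ which is not homotopy equivalent to a Milnor fibre, nor to any $M_\bv$.
\end{proposition}

\begin{proof}
Let $\mu_0$ be the golden ratio. This cusp is given by the lattice $\Lambda=\Z[\mu_0]$, placed in $\R^2$ by its two real embeddings, and by $g=g_0^2$, where $g_0=\mathrm{diag}(\mu_0,-\mu_0^{-1})$ \cite{Hirzebruch}. Note that $g_0$ preserves $\Lambda$. Let $\Lambda\rtimes g_0^\Z$ act on $T^\ast\R^2$ by cotangent lifts, and set
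\[
W=\{(\theta,p)\,:\,p_1>0,\ |p_1p_2|\le\epsilon^3\}\big/\big(\Lambda\rtimes g_0^\Z\big),\qquad\lambda=p_1\,d\theta_1+p_2\,d\theta_2.
\]
This is a compact Liouville domain. The element $g_0$ exchanges the two hypersurfaces $p_1p_2=\pm\epsilon^3$. So $\partial W=\{p_1>0,\ p_1p_2=\epsilon^3\}/G$, which by \eqref{eq:model} is $\{\phi=\epsilon\}$ with its contact form $\lambda_0$. By Lemma \ref{lem:nocritical} and Gray stability, this is the contact link of the cusp.

The domain $W$ is a Lagrangian torus bundle over a M\"obius band. Its tangent bundle is pulled back from the complexified tangent bundle of the band, so $c_1(W)=0$. Finally, $W$ retracts onto the closed three-manifold $\{p_2=0\}$. Hence $H_3(W;\Z/2)\neq0$, whereas Milnor fibres and the domains $M_\bv$ have the homotopy type of two-complexes.
\end{proof}

The domain $W$ is the quotient, by a free involution, of one of the Liouville domains with disconnected boundary found by Mitsumatsu \cite{Mitsumatsu} and Geiges \cite{Geiges}. We do not know whether every Stein filling of a cusp link with $c_1=0$ is a Milnor fibre.

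\subsection{Degenerate cusps}
The construction of the almost toric fibration used the cusp only through Proposition \ref{prop:collar}. We expect an analogue of that proposition for smoothings of degenerate cusps, where the tori have to be continued through the necks along the double curves. Theorem \ref{thm:recognition} would then apply to the Milnor fibres of the Gross--Hacking--Keel mirror families of arbitrary Looijenga pairs.

\end{document}
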